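\documentclass[a4paper,12pt]{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Ka}{\operatorname{Ka}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
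\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Surfaces whose cscK cone has infinitely many components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
On a compact K\"ahler manifold without holomorphic vector fields, the classes of constant scalar curvature K\"ahler (cscK) metrics are known to form an open cone. We consider the problem of whether this cone is connected, or at least has finitely many components. We show that finiteness fails in every dimension $n\geq 2$, and in particular for explicit rational surfaces with trivial automorphism group. The K\"ahler cone of these surfaces maps to a plane tiled by hexagons. There are cscK classes over the interior of each hexagon, while all polarisations over the edges are $K$-unstable. The proof combines gluing theorems with a sharp inequality on Newton-Okounkov polygons. As a consequence, the tensor product of two $K$-stable polarisations of a surface can be $K$-unstable.\\
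\textbf{MSC 2020:} 32Q26, 53C55 (Primary) 14J26 (Secondary)
\end{abstract}

\section{Introduction}
The polarisations of a projective surface for which a given vector bundle is slope stable form a convex set, because the slope inequalities are linear (see e.g. \cite{GKP}, Section 3). So any two polarisations for which a simple bundle admits a Hermite-Einstein metric are joined by a segment of polarisations with the same property.

Much less is known about the corresponding problem for the manifold itself. Here Hermite-Einstein metrics are replaced by constant scalar curvature K\"ahler metrics (\emph{cscK metrics}), and slopes by Donaldson-Futaki invariants, which are nonlinear in the polarisation. In this paper we show that the picture for bundles breaks down completely, already on surfaces without automorphisms.

\subsection{The cscK cone}
Let $M$ be a compact K\"ahler manifold with K\"ahler cone $\Ka(M)$. The \emph{cscK cone} $\cC(M)\subset\Ka(M)$ is the set of classes containing a cscK metric. Holomorphic vector fields confine $\cC(M)$ to the zero locus of the Futaki character. We are interested in the case when there are none, so that $\cC(M)$ is governed by inequalities only. The following facts are classical.

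\begin{thm}\label{ClassicalThm}
Suppose $H^0(M,T_M)=0$.
\begin{itemize}
\item[$(i)$] \emph{(LeBrun-Simanca \cite{LS})} The cone $\cC(M)$ is open in $\Ka(M)$.
\item[$(ii)$] \emph{(Donaldson \cite{Don05}, Stoppa \cite{Sto09})} If $L$ is an ample $\Q$-divisor with $c_1(L)\in\cC(M)$, then $(M,L)$ is $K$-stable.
\end{itemize}
\end{thm}

There are further general results of a local nature. For example the $K$-semistable locus is closed (see Sj\"ostr\"om Dyrefelt \cite{SD}), and the divisorially stable locus is open (Boucksom-Jonsson \cite{BJ}). The problem of describing $\cC(M)$ globally on rational surfaces was raised by Rollin and Singer \cite{RS}. Ross and Thomas \cite{RT} showed that it can be a nonempty proper subset of $\Ka(M)$, and many more unstable polarisations of rational surfaces are found in \cite{CM,MG}.

The first global question is the following: \emph{when $H^0(M,T_M)=0$, is $\cC(M)$ connected, and if not, does it have finitely many components?} A positive answer would mean that all cscK classes can be reached from one of them, or from finitely many, by a continuity method in the K\"ahler class. The closest published result we know of is due to Boyer, Huang, Legendre and T{\o}nnesen-Friedman \cite{BHLT}, who show that the extremal locus in a cone of Reeb vector fields can be disconnected. That result concerns a torus of symmetries, and does not apply to our question.

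\begin{thm}\label{MainThm}
There exists a smooth projective rational surface $X$, with trivial automorphism group, such that $\cC(X)$ has infinitely many connected components.
\end{thm}

\subsection{Surfaces of type $\widetilde{E}_6$}\label{E6SecIntro}
Theorem \ref{MainThm} follows from a more precise result on a well-known class of surfaces. They include Okamoto's spaces of initial conditions for the fourth Painlev\'e equation, see Sakai \cite{Sak}.

\begin{definition}\label{ModelDef}
Fix a line $\ell\subset\PP^2$, distinct points $p_1,p_2,p_3\in\ell$, and smooth germs of curves $C_i$ at $p_i$, transverse to $\ell$. Let $\pi\!:X\to\PP^2$ be obtained by blowing up three times along each $C_i$, that is, at $p_i$ and then twice more at the point of the proper transform of $C_i$ lying over $p_i$. We say that $X$ is \emph{of type $\widetilde{E}_6$}, and we call any morphism $\pi$ of this form a \emph{plane model} of $X$.
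\end{definition}

Write $H$ for the pullback of a line, and $E_{ij}$ for the total transform of the $j$-th exceptional divisor over $p_i$. Then $X$ contains the $(-1)$-curves $P_i=E_{i3}$ and the seven $(-2)$-curves
\begin{equation}\label{Thetas}
\Theta_0=H-E_{11}-E_{21}-E_{31},\quad \Theta_{i1}=E_{i1}-E_{i2},\quad \Theta_{i2}=E_{i2}-E_{i3},
\end{equation}
which support the anticanonical divisor $D=3\Theta_0+2\sum_i\Theta_{i1}+\sum_i\Theta_{i2}$. We say that $X$ is \emph{unnodal} if it contains no other smooth rational $(-2)$-curves.

The orthogonal complement $Q\subset H^2(X,\Z)$ of the curves \eqref{Thetas} has the basis
\begin{equation*}
\alpha_i=H-E_{i1}-E_{i2}-E_{i3},\quad i=1,2,3,
\end{equation*}
and $\alpha_1+\alpha_2+\alpha_3=-K_X$. Let $\cA$ be the affine plane of real linear forms on $Q$ with value $1$ on $-K_X$. Since $-K_X$ is effective, there is a continuous map
\begin{equation*}
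\Phi\!:\Ka(X)\to\cA,\qquad \Phi(\Omega)(\alpha)=\frac{\Omega\cdot\alpha}{-K_X\cdot\Omega}.
\end{equation*}
Evaluation on the $\alpha_i$ identifies $\cA$ with the Euclidean plane $\{\lambda_1+\lambda_2+\lambda_3=1\}\subset\R^3$. Its integral points form a triangular lattice $\Lambda$, whose Voronoi cells are regular hexagons. We call the union $\cH$ of their boundaries the \emph{honeycomb}.

\begin{thm}\label{HoneycombThm}
Suppose $X$ is an unnodal surface of type $\widetilde{E}_6$. Then $H^0(X,T_X)=0$, and
\begin{itemize}
\item[$(i)$] every ample $\Q$-divisor $L$ with $\Phi(L)\in\cH$ is $K$-unstable, and no K\"ahler class in $\Phi^{-1}(\cH)$ contains a cscK metric;
\item[$(ii)$] each open hexagon of $\cA\setminus\cH$ contains the image of a rational cscK class.
\end{itemize}
In particular, $\cC(X)$ has infinitely many connected components.
\end{thm}

The proof occupies Sections \ref{ModelsSec}-\ref{ExistenceSec}. In Section \ref{ExamplesSec} we write down unnodal surfaces with trivial automorphism group, and so obtain Theorem \ref{MainThm}. We also show there that Theorem \ref{HoneycombThm} applies to rational elliptic surfaces, with a fibre of type $IV^*$, given by a general cubic and a triple line.

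Let us describe the argument. The lattice $\Lambda$ cuts $\cA$ into triangles, and each triangle corresponds to a plane model. So it is enough to work over a single triangle.

For $(i)$, we test stability with the two curves $\Theta_0$ and $\Theta_{11}$, using the valuative invariant of Dervan and Legendre \cite{DL}. One Newton-Okounkov polygon computes both invariants. Over the honeycomb this polygon has two parallel edges, and moving the polarisation in the direction of $-K_X$ only lengthens them. This expresses the invariants through the variances of two functions of one variable, and an elementary inequality shows that one of the invariants is negative.

For $(ii)$, we use the gluing theory of Arezzo, Pacard and Singer \cite{AP,APS}, in the form due to Sz\'ekelyhidi \cite{Sz}. We start from a K\"ahler-Einstein surface and blow up in a carefully chosen order, at decreasing scales, until no vector fields are left. This technique was applied to rational elliptic surfaces in \cite{Sto24}.

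\begin{rmk}
Hattori \cite{Hat} proved that a rational elliptic surface with a section and a fibre of type $IV^*$ is $K$-unstable in adiabatic classes. To disconnect $\cC(X)$ we need instability along the whole of $\Phi^{-1}(\cH)$, where no small parameter is available.
\end{rmk}

\begin{rmk}
We do not determine $\cC(X)$ exactly. In particular we do not know if its part lying over a single hexagon is connected.
\end{rmk}

\subsection{Tensor products and higher dimensions}
The following consequences are proved in Section \ref{ConsequencesSec}.

\begin{cor}\label{TensorCor}
On the surface $X$ of Theorem \ref{MainThm} there are ample line bundles $L$, $L'$, both cscK (hence $K$-stable), such that $L\otimes L'$ is $K$-unstable.
\end{cor}

\begin{cor}\label{HigherCor}
For each $n\geq2$ there exists a smooth projective $n$-fold $M$ with $H^0(M,T_M)=0$ such that $\cC(M)$ has infinitely many connected components.
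\end{cor}

The range of dimensions is optimal, as all K\"ahler classes on a curve are cscK.

\section{Plane models}\label{ModelsSec}
In this Section $X$ is unnodal. To a plane model $\pi$ we attach the triangle
\begin{equation*}
\cT_\pi=\{\lambda_1,\lambda_2,\lambda_3\geq0\}\subset\cA,
\end{equation*}
whose vertices are the standard basis vectors $e_1,e_2,e_3\in\Lambda$. It is one of the equilateral triangles cut out by the lines $\lambda_i\in\Z$. The intersection $\cH\cap\cT_\pi$ is the set of points of $\cT_\pi$ whose two largest coordinates are equal.

We recall the standard reflections of plane models (see \cite{Sak}). Let $T_i\subset X$ be the proper transform of the tangent line to $C_i$ at $p_i$. Its class is either $H-E_{i1}-E_{i2}$ or $\alpha_i$, and the second case is excluded since $X$ is unnodal. So $T_i$ is a $(-1)$-curve, with
\begin{equation}\label{TangentClass}
T_i-P_i=\alpha_i.
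\end{equation}
It meets $\Theta_{i2}$ transversely at one point, and it is disjoint from the other curves \eqref{Thetas} and from all the $P_j$.

Now contract $T_1,\Theta_{12},\Theta_{11}$, in this order, and likewise $P_j,\Theta_{j2},\Theta_{j1}$ for $j=2,3$. The result is a smooth rational surface of Picard rank $1$, that is $\PP^2$. The image of $\Theta_0$ has self-intersection $1$, so it is a line, and the three chains map to distinct points of it. A disc transverse to $T_1$, $P_2$ or $P_3$ at a general point maps to a smooth germ transverse to this line. Thus we have a new plane model $\pi'$, with the same curves \eqref{Thetas}.

By \eqref{TangentClass}, its classes are $E'_{1j}=E_{1j}+\alpha_1$, $E'_{ij}=E_{ij}$ for $i\neq1$, and $H'=H+\alpha_1$. Therefore
\begin{equation*}
(\alpha'_1,\alpha'_2,\alpha'_3)=(-\alpha_1,\,\alpha_2+\alpha_1,\,\alpha_3+\alpha_1),\qquad (\lambda'_1,\lambda'_2,\lambda'_3)=(-\lambda_1,\,1-\lambda_3,\,1-\lambda_2).
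\end{equation*}
This change of coordinates is an isometry preserving $\Lambda$, so both models define the same honeycomb. The triangle $\cT_{\pi'}$ is the neighbour of $\cT_\pi$ across the side $\lambda_1=0$. Permuting the indices and iterating, we obtain

\begin{lemma}\label{ModelsLemma}
Each triangle of the tiling is $\cT_{\pi}$ for some plane model $\pi$ defining the same lattice $\Lambda$ and honeycomb $\cH$. In particular, for a suitable choice of such a model and of the order of the points $p_i$, a given point of $\Lambda$ equals $e_1$; and for a suitable choice, a given point of $\cH$ satisfies $\lambda_2=\lambda_3\geq\lambda_1\geq0$.
\end{lemma}

\section{$K$-instability over the honeycomb}\label{InstabilitySec}
In this Section $X$ is any surface of type $\widetilde{E}_6$, with a fixed plane model.

Let $L$ be an ample $\Q$-divisor and $F\subset X$ an irreducible curve. Recall that $F$ is \emph{dreamy} if, after scaling $L$ to be integral, the algebra $\bigoplus_{k,j\geq0}H^0(X,kL-jF)$ is finitely generated. Set
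\begin{equation}\label{BetaDef}
S_L(F)=\frac1{L^2}\int_0^\infty\vol(L-xF)\,dx,\qquad \beta_L(F)=1-\frac{d}{d\tau}\Big|_{\tau=0}S_{L-\tau K_X}(F).
\end{equation}
Differentiating under the integral sign gives
\begin{equation*}
L^2\,\beta_L(F)=L^2+2\,\frac{-K_X\cdot L}{L^2}\int_0^\infty\vol(L-xF)\,dx+\int_0^\infty\vol'(L-xF)\cdot K_X\,dx,
\end{equation*}
which is the invariant of \cite{DL} for a divisor of log discrepancy $1$.

\begin{thm}[Dervan-Legendre \cite{DL}, Theorem 3.1]\label{DLThm}
If $(X,L)$ is $K$-semistable and $F$ is dreamy, then $\beta_L(F)\geq0$.
\end{thm}

\subsection{First step: the polygon}
We use leading exponents of sections, as in the theory of Newton-Okounkov bodies \cite{LM,And}. Write
\begin{equation*}
L=hH-\sum_{i,j}\eps_{ij}E_{ij},\qquad s_{ij}=\eps_{i1}+\cdots+\eps_{ij}.
\end{equation*}
Ampleness gives $\eps_{i1}>\eps_{i2}>\eps_{i3}>0$ and $h>\eps_{11}+\eps_{21}+\eps_{31}$. We assume that $\Phi(L)\in\cT_\pi$, that is,
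\begin{equation*}
L\cdot\alpha_i=h-s_{i3}\geq0,\quad i=1,2,3.
\end{equation*}
For $y\geq0$ define
\begin{equation*}
m_i(y)=\max\Big\{s_{i1}-y,\ \frac{s_{i2}-y}2,\ \frac{s_{i3}-y}3,\ 0\Big\}.
\end{equation*}
This is a convex function with successive slopes $-1,-\frac12,-\frac13,0$, changing where $m_i$ reaches the values $\eps_{i2},\eps_{i3},0$. Writing $r_+=\max\{r,0\}$, we have for $y,m\geq0$
\begin{equation}\label{Staircase}
m<m_i(y)\iff y<\sum_{j}(\eps_{ij}-m)_+.
\end{equation}
The function $g(y)=h-y-\sum_im_i(y)$ is concave, with $g(0)>0$ and $g(h)=0$. So it is positive on $[0,h)$. Our polygon is
\begin{equation*}
\Delta_L=\{(y,m)\,:\,0\leq y\leq h,\ m_1(y)\leq m\leq h-y-m_2(y)-m_3(y)\}.
\end{equation*}

Suppose for the moment that $L$ is integral, and let
\begin{equation*}
\Gamma_L=\{(y,m)\in\Z^2\,:\,y\geq0,\ m\geq m_1(y),\ y+m+\lceil m_2(y)\rceil+\lceil m_3(y)\rceil\leq h\}.
\end{equation*}
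For integral $y$ we have $\lceil m_i(y)\rceil\leq m_i(y)+\frac23$. So for $0\leq y<h$ the integer $h-y+1-\sum_i\lceil m_i(y)\rceil$ is at least $g(y)-1>-1$, and for $y=h$ it equals $1$. Being nonnegative, it counts the points of $\Gamma_L$ with first coordinate $y$. Summing over $y$ and using \eqref{Staircase}, we find
\begin{equation}\label{Count}
\#\Gamma_L=\frac{(h+1)(h+2)}2-\sum_{i,j}\frac{\eps_{ij}(\eps_{ij}+1)}2.
\end{equation}

Choose local coordinates $(z,w)$ at $p_i$ with $\ell=\{z=0\}$ and $C_i=\{w=0\}$. The $j$-th exceptional curve over $p_i$ gives the monomial valuation with weights $(1,j)$. So $H^0(X,L)$ is the space of forms $f$ of degree $h$ whose expansion at each $p_i$ contains only monomials $z^yw^m$ with $m\geq m_i(y)$. Counting the forbidden monomials by \eqref{Staircase} and comparing with \eqref{Count} shows that
\begin{equation}\label{LowerBound}
h^0(X,L)\geq\#\Gamma_L.
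\end{equation}

Let $f\neq0$ be a section, and consider the exponents $(y,m)$ in its expansion at $p_1$. The orders of vanishing of $f$ along $\Theta_0$ and $\Theta_{11}$ are the minima over these exponents of the functions
\begin{equation*}
y\qquad\text{and}\qquad x:=y+m-\eps_{11},
\end{equation*}
respectively. Let $\nu_0(f)=(y',m')$ be the exponent for which $(y,m)$ is lexicographically least, and $\nu_1(f)=(y'',m'')$ the one for which $(y+m,y)$ is lexicographically least. Both $\nu_0$ and $\nu_1$ are additive on products.

We claim that they take values in $\Gamma_L$. Dividing $f$ by the $y'$-th power of the equation of $\ell$ and restricting to $\ell$ gives a nonzero binary form of degree $h-y'$. It vanishes to order $m'$ at $p_1$, and to order at least $\lceil m_i(y')\rceil$ at $p_i$ for $i=2,3$. Hence $\nu_0(f)\in\Gamma_L$. Next, we have $y''\geq y'$ and $y''+m''\leq y'+m'$. Since $m_2$, $m_3$ are nonincreasing and $m''\geq m_1(y'')$, it follows that $\nu_1(f)\in\Gamma_L$ too.

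Each of $\nu_0,\nu_1$ takes exactly $h^0(X,L)$ values. By \eqref{LowerBound}, \emph{each of them has image equal to $\Gamma_L$}.

We apply this to all multiples of $L$. The semigroup $\{(k,y,m):(y,m)\in\Gamma_{kL}\}$ is a projection of the semigroup of lattice points in a rational polyhedral cone, as we see by introducing integer variables bounding $m_2$ and $m_3$ from above. So it is finitely generated, by Gordan's Lemma.

Let $(\nu,F)$ be $(\nu_0,\Theta_0)$ or $(\nu_1,\Theta_{11})$, and choose finitely many sections $f_a\in H^0(X,k_aL)$ whose values $(k_a,\nu(f_a))$ generate this semigroup. For each point of $\Gamma_{kL}$ choose a monomial in the $f_a$, of degree $k$, with that value. These monomials form a basis of $H^0(X,kL)$. Since their values are distinct and $\nu$ refines $\ord_F$, those vanishing to order at least $j$ along $F$ form a basis of $H^0(X,kL-jF)$. So the bigraded algebra of $F$ is generated by the $f_a$, placed in the bidegrees $(k_a,j)$ with $0\leq j\leq\ord_Ff_a$.

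Finally, $\Gamma_{kL}$ differs from $k\Delta_L\cap\Z^2$ by $O(k)$ points. So $\vol(L-c\Theta_0)$ and $\vol(L-c\Theta_{11})$ are twice the areas of $\Delta_L\cap\{y\geq c\}$ and $\Delta_L\cap\{x\geq c\}$, respectively. Integrating over $c$ and using homogeneity in $L$, we obtain

\begin{lemma}\label{PolygonLemma}
Let $L$ be an ample $\Q$-divisor with $L\cdot\alpha_i\geq0$ for all $i$. Then $\Theta_0$ and $\Theta_{11}$ are dreamy, and $S_L(\Theta_0)$, $S_L(\Theta_{11})$ are the mean values of $y$ and of $x$ over $\Delta_L$, respectively.
\end{lemma}

\subsection{Second step: the invariants}
From now on we assume
\begin{equation*}
L\cdot\alpha_2=L\cdot\alpha_3\geq L\cdot\alpha_1\geq0,
\end{equation*}
and we scale $L$ so that $-K_X\cdot L=1$. Thus $s:=s_{23}=s_{33}$ satisfies $3h-2s-s_{13}=1$. Set
\begin{equation*}
d=L\cdot\alpha_1=h-s_{13},\qquad \gamma=\eps_{12}-\eps_{13},\qquad b=h-\eps_{11}.
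\end{equation*}
Since $b-d=\eps_{12}+\eps_{13}$, we have
\begin{equation}\label{Constraints}
0\leq d\leq\tfrac13,\qquad\gamma>0,\qquad b>d+\gamma.
\end{equation}
We describe $\Delta_L$ in the affine coordinates $(u,x)$, where
\begin{equation}\label{uDef}
u=1+s_{13}-y-3m=2y-3x+u_0,\qquad u_0=1+s_{13}-3\eps_{11}.
\end{equation}
Its boundary consists of the following parts.
\begin{itemize}
\item[$(a)$] The graph $m=h-y-m_2(y)-m_3(y)$, on which $x=b-m_2(y)-m_3(y)$. For $y\geq s$ this is the edge $x=b$, $0\leq u\leq1-d$. It is preceded by an edge where $m_2$, $m_3$ both have slope $-\frac13$, which lies on $u=0$. On the earlier edges $\kappa=dx/dy$ is greater than $\frac23$, so $dx/du=-\kappa/(3\kappa-2)<-\frac13$.
\item[$(b)$] The edge $y=0$, on which $dx/du=-\frac13$.
\item[$(c)$] The graph $m=m_1(y)$. Its edge of slope $-1$ lies on $x=0$. Its edge of slope $-\frac12$ is $x=u-1+\gamma$, $1-\gamma\leq u\leq1$. Its edge of slope $-\frac13$ lies on $u=1$. Its edge $m=0$ (a point if $d=0$) is $x=b-(u-1+d)$, $1-d\leq u\leq1$.
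\end{itemize}
Therefore $\Delta_L=\{0\leq u\leq1,\ x_-(u)\leq x\leq x_+(u)\}$, where $x_-$ is convex and
\begin{equation}\label{Graphs}
x_-(u)=\varphi(u)+(u-1+\gamma)_+,\qquad x_+(u)=b-(u-1+d)_+.
\end{equation}
Here $\varphi\geq0$ is continuous and piecewise linear, vanishes on $[1-\gamma,1]$, and satisfies
\begin{equation}\label{Slope}
\varphi'\leq-\tfrac13\quad\text{wherever }\varphi>0.
\end{equation}

Now replace $L$ with $L-\tau K_X$, for small rational $\tau>0$. This adds $3\tau$ to $h$ and $\tau$ to each $\eps_{ij}$. The numbers $L\cdot\alpha_i$, $d$, $\gamma$, $u_0$ are unchanged, while $b$ increases by $2\tau$. On $[0,s]$ both $m_2$ and $m_3$ increase by $\tau$, so $b-m_2-m_3$ is unchanged there. Thus \emph{$x_-$ is unchanged, and $x_+$ is replaced by $x_++2\tau$}.

For a function $\psi$ of $u$, write $\av\psi=\int_0^1\psi\,du$ and $\Var\psi=\av{\psi^2}-\av\psi^2$. Let $\rho=x_+-x_-$. The mean values of $x$ and $u$ over the polygon of $L-\tau K_X$ are
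\begin{equation*}
\bar x(\tau)=\frac{\av{(x_++2\tau)^2-x_-^2}}{2\av{\rho+2\tau}},\qquad \bar u(\tau)=\frac{\av{u(\rho+2\tau)}}{\av{\rho+2\tau}},
\end{equation*}
and we compute
\begin{equation*}
\bar x'(0)=1-\frac{\Var x_+-\Var x_-}{\av\rho^2},\qquad \bar u'(0)=-\frac{\av{(2u-1)\rho}}{\av\rho^2}.
\end{equation*}
By \eqref{uDef} the mean value of $y$ is $\frac12(\bar u+3\bar x-u_0)$. So \eqref{BetaDef} and Lemma \ref{PolygonLemma} give
\begin{equation}\label{BetaFormulae}
\beta_L(\Theta_{11})=\frac{\Var x_+-\Var x_-}{\av\rho^2},\qquad \beta_L(\Theta_0)=-\frac{R}{2\av\rho^2},
\end{equation}
where
\begin{equation*}
R=\av\rho^2-3(\Var x_+-\Var x_-)-\av{(2u-1)\rho}.
\end{equation*}

\subsection{Third step: an inequality}
\begin{lemma}\label{InequalityLemma}
If $\Var x_-\leq\Var x_+$, then $R>0$.
\end{lemma}
\begin{proof}
For $0\leq a\leq1$, the function $\psi=(u-1+a)_+$ satisfies
\begin{equation*}
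\av\psi=\frac{a^2}2,\qquad\av{\psi^2}=\frac{a^3}3,\qquad\av{(2u-1)\psi}=\frac{a^2}2-\frac{a^3}3.
\end{equation*}
We introduce the polynomials
\begin{equation*}
V(a)=\frac{a^3}3-\frac{a^4}4,\qquad W(a)=\frac{a^2}2-\frac{4a^3}3+\frac{3a^4}4.
\end{equation*}
They are increasing on $[0,\frac13]$, as $V'=a^2(1-a)$ and $W'=a(1-a)(1-3a)$. By \eqref{Graphs} we have $\Var x_+=V(d)$ and
\begin{equation}\label{RSplit}
R=\av\rho^2+\big(3\Var x_-+\av{(2u-1)x_-}\big)+W(d).
\end{equation}
Define $t\geq0$ by $\av\varphi=\frac32t^2$, so that $\av{x_-}=\frac12(3t^2+\gamma^2)$. We need three estimates:
\begin{equation}\label{ThreeEstimates}
\av{\varphi^2}\geq t^3,\qquad\av{3\varphi^2+2u\varphi}\geq6t^3,\qquad\Var x_-\geq\tfrac13\av{x_-}^2.
\end{equation}
For the first, let $N(u)=\int_u^1\varphi$. By \eqref{Slope}, $N(u)\leq-3\int_u^1\varphi\varphi'=\frac32\varphi(u)^2$. Hence
\begin{equation*}
\av{\varphi^2}\geq-\int_0^1\big(\tfrac23N\big)^{1/2}N'\,du=\big(\tfrac23N(0)\big)^{3/2}=t^3.
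\end{equation*}
For the second, since $\varphi\geq0$ we have pointwise $3\varphi^2+2(u-3t)\varphi\geq-\frac13(3t-u)_+^2$. The integral of the right hand side is at least $-3t^3$, and $6t\av\varphi=9t^3$.

For the third, let $x^*$ be the nondecreasing rearrangement of $x_-$. As $x_-$ is convex with minimum $0$, the function $x^*$ is convex with $x^*(0)=0$, so $x^*(u)/u$ is nondecreasing. Chebyshev's inequality for the measure $u\,du$ gives $\av{ux^*}\geq\frac23\av{x^*}$. By Cauchy-Schwarz, $\frac49\av{x_-}^2\leq\frac13\av{x_-^2}$, which is the claim.

By assumption $\Var x_-\leq V(d)\leq V(\frac13)=\frac1{108}$. The third estimate then gives $\av{x_-}\leq\frac16$, that is
\begin{equation}\label{Ellipse}
9t^2+3\gamma^2\leq1.
\end{equation}
In particular $t\leq\frac13$ and $\gamma<\frac23$.

Next we show that
\begin{equation}\label{dBound}
d\geq t-\frac\gamma3.
\end{equation}
Suppose instead that $t':=t-\gamma/3>d$, so that $t>t'>0$. Splitting $\Var x_-$ as $\frac13\Var x_-+\frac23\Var x_-$, and using the first and third estimates on the two parts, we get
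\begin{align*}
\Var x_-&\geq\frac{t^3}3+\frac{\gamma^3}9-\frac{\av{x_-}^2}9=V(t)+\frac{\gamma^3}9-\frac{t^2\gamma^2}6-\frac{\gamma^4}{36}\\
&\geq V(t)+\frac\gamma{12}(\gamma^2-2t^2\gamma)\geq V(t)-\frac{\gamma t^4}{12}.
\end{align*}
On the other hand $V'(a)\geq\frac23a^2$ on $[0,\frac13]$, so
\begin{equation*}
V(t)-V(d)\geq\frac29(t^3-t'^3)\geq\frac2{27}\gamma t^2>\frac{\gamma t^4}{12}.
\end{equation*}
Together these give $\Var x_->V(d)$, a contradiction. This proves \eqref{dBound}.

We can now bound the three terms of \eqref{RSplit}. The function $a-a^2/2$ is increasing and $1$-Lipschitz on $[0,\frac13]$. So \eqref{Constraints}, \eqref{dBound} and $\gamma<\frac23$ give
\begin{equation*}
\av\rho=b-\frac{d^2}2-\av{x_-}>\Big(d-\frac{d^2}2\Big)+\gamma-\frac{\gamma^2}2-\frac{3t^2}2\geq t-2t^2+\frac\gamma3>0,
\end{equation*}
whence
\begin{equation}\label{Term1}
\av\rho^2>(t-2t^2)^2+\frac{2\gamma}3(t-2t^2).
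\end{equation}
By the second estimate in \eqref{ThreeEstimates} and by \eqref{Ellipse},
\begin{align}\label{Term2}
\nonumber3\Var x_-+\av{(2u-1)x_-}&\geq6t^3-\frac{3t^2}2-\frac{27t^4}4+\gamma^2\Big(\frac12+\frac{2\gamma}3-\frac{9t^2}2-\frac{3\gamma^2}4\Big)\\
&\geq6t^3-\frac{3t^2}2-\frac{27t^4}4.
\end{align}
On $[0,t]$ we have $W'(a)\leq a(1-3a)\leq\min\{t,\frac1{12}\}\leq2(t-2t^2)$, where the last step is checked separately for $t\leq\frac14$ and $\frac14\leq t\leq\frac13$. So \eqref{dBound} implies
\begin{equation}\label{Term3}
W(d)\geq W(t)-\frac{2\gamma}3(t-2t^2).
\end{equation}
Adding \eqref{Term1}, \eqref{Term2} and \eqref{Term3}, we conclude that
\begin{equation*}
R>(t-2t^2)^2+6t^3-\frac{3t^2}2-\frac{27t^4}4+W(t)=\frac23\,t^3(1-3t)\geq0.\qedhere
\end{equation*}
\end{proof}

By \eqref{BetaFormulae}, the Lemma says that one of $\beta_L(\Theta_{11})$, $\beta_L(\Theta_0)$ is negative. In view of Lemma \ref{PolygonLemma} and Theorem \ref{DLThm}, we have proved

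\begin{prop}\label{InstabilityProp}
Let $X$ be a surface of type $\widetilde{E}_6$, and $L$ an ample $\Q$-divisor such that $L\cdot\alpha_2=L\cdot\alpha_3\geq L\cdot\alpha_1\geq0$. Then $(X,L)$ is $K$-unstable.
\end{prop}

\begin{rmk}
Lemma \ref{InequalityLemma} is sharp. Both invariants tend to zero as $L$ approaches $\frac13H$, the class of a Fubini-Study metric on $\PP^2$, for which $d=t=\frac13$ and $\gamma=0$.
\end{rmk}

\begin{rmk}
Proposition \ref{InstabilityProp} applies to the surface of the pencil $|(z_0+z_1+z_2)^3,\,z_0z_1z_2|$, with any polarisation which is symmetric in the three base points. Such classes are stated to be cscK in \cite{Sto24}, Section 4.1. The discrepancy arises because the base points are collinear, so their blowup is not a del Pezzo surface as asserted there. Our proofs do not depend on the results of \cite{Sto24}.
\end{rmk}

\section{CscK metrics over the hexagons}\label{ExistenceSec}
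In this Section $X$ is unnodal, with a fixed plane model. We omit pullbacks of classes from the notation. We use the following special case of \cite{Sz}, Theorem 1.

\begin{thm}[Sz\'ekelyhidi]\label{GluingThm}
Let $(Y,\omega)$ be a compact cscK surface, and $\mu$ the moment map of its group of Hamiltonian isometries, normalised to have mean zero. Let $q_1,\ldots,q_r$ be distinct points such that either $\sum_i\mu(q_i)=0$, or all $q_i$ are fixed by this group. Then, for all sufficiently small $\delta>0$, the blowup of $Y$ at these points admits an extremal metric in the class $[\omega]-\delta\sum_i[E_{q_i}]$.
\end{thm}

Recall also that an extremal metric is cscK if the Futaki character of its class vanishes. All the parameters $\delta_i$ below are positive rational numbers, each chosen sufficiently small after the previous ones.

\subsection{First step: two points on the del Pezzo of degree $6$}
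Choose affine coordinates $(z_2,z_3)$ on $\PP^2\setminus\ell$ such that $\{z_i=0\}$ is the tangent line to $C_i$, for $i=2,3$. This gives a toric structure on $\PP^2$, for which the first two blowups along $C_2$ and along $C_3$ are toric. Let $B_i$ be the exceptional curve of the second blowup over $p_i$. After these four blowups the toric boundary is the cycle of curves
\begin{equation*}
\ell,\ \Theta_{21},\ B_2,\ T_2,\ T_3,\ B_3,\ \Theta_{31},
\end{equation*}
with self-intersections $-1,-2,-1,-1,-1,-1,-2$. Contracting $\ell$ to a point $o$ gives a toric surface $S$ whose boundary is a hexagon of $(-1)$-curves. So $S$ is the del Pezzo surface of degree $6$, and $B_2$, $B_3$ are opposite sides of the hexagon. As a class on $X$,
\begin{equation}\label{AnticanonicalS}
-K_S=4H-2E_{21}-E_{22}-2E_{31}-E_{32}.
\end{equation}

Let $q_i\in B_i$ be the centre of the third blowup along $C_i$. It is not on $\Theta_{i1}$ since $C_i$ is smooth, and it is not on $T_i$ since $X$ is unnodal. So it is not a torus fixed point.

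The character $c=z_2z_3$ restricts to a coordinate on both $B_2$ and $B_3$. Its kernel $G\cong\C^*$ fixes these curves pointwise. After rescaling $z_2$ we may assume $c(q_2)c(q_3)=1$. The maps
\begin{equation*}
\iota(z_2,z_3)=(z_2^{-1},z_3^{-1}),\qquad\sigma(z_2,z_3)=(z_3,z_2)
\end{equation*}
extend to involutions of $S$. Both exchange $B_2$ with $B_3$ and act on $G$ by inversion. Moreover $\iota(q_2)=q_3$ and $\sigma(o)=o$.

The surface $S$ is K\"ahler-Einstein \cite{TY}, and $\Aut_0(S)=(\C^*)^2$. By uniqueness \cite{BM}, its K\"ahler-Einstein metrics in $c_1(S)$ form an affine space under $(\C^*)^2/(S^1)^2$. The involution $\iota$ acts on this space by a point reflection, so it fixes one metric. For this metric $\mu\circ\iota=-\mu$, and so $\mu(q_2)+\mu(q_3)=0$.

By Theorem \ref{GluingThm}, $Y_1=\Bl_{q_2,q_3}S$ has an extremal metric in the class
\begin{equation*}
L_1=-K_S-\delta_1(E_{23}+E_{33}).
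\end{equation*}
We have $\Aut_0(Y_1)=G$. Since $\iota$ lifts to $Y_1$, preserves $L_1$ and inverts $G$, the Futaki character vanishes. So the metric is cscK.

\subsection{Second step: the fixed point}
The surface $Y_2=\Bl_oY_1$ is $\PP^2$ blown up three times along each of $C_2$ and $C_3$, and the exceptional curve over $o$ is $\ell$. As $G$ fixes $o$, Theorem \ref{GluingThm} gives an extremal metric in the class
\begin{equation*}
L_2=L_1-\delta_2[\ell],
\end{equation*}
and $\Aut_0(Y_2)=G$. The involution $\iota$ does not lift to $Y_2$, so we use $\sigma$, after a deformation.

Let $Y_2(q)$ be the surface obtained by replacing $q_3$ with a variable point $q$ of the torus orbit in $B_3$. These surfaces form a smooth projective family over $\C^*$, with a fibrewise action of $G$. The natural actions on $K_S$ and on the line bundles of the exceptional curves linearise the integral multiples of $L_2$ in this family. The equivariant Euler characteristic of $kL_2$, a virtual representation of $G$, is therefore independent of $q$.

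For $q=\sigma(q_2)$ the involution $\sigma$ lifts to $Y_2(q)$, compatibly with the linearisation. So this virtual representation is invariant under inversion. Returning to $q=q_3$, we see that the total weight of $G$ on $H^0(Y_2,kL_2)$ is zero for all large divisible $k$.

The integral of the Hamiltonian determined by the linearisation, and the Futaki character, are linear combinations of the two leading coefficients of this total weight (\cite{Don02}, Section 2.2). So both vanish. Thus the metric on $Y_2$ is cscK, and the normalised moment map $\mu$ of $S^1\subset G$ is the one determined by the linearisation.

\subsection{Third step: removing the vector fields}
The group $G$ acts nontrivially on $\ell\subset Y_2$, with two fixed points and one open orbit, which contains $p_1$. The values of $\mu$ at the fixed points are given by the weights of $L_2$. These weights do not depend on $q$, and $\sigma$ exchanges the two points, so they are opposite. They are also distinct, because $L_2\cdot\ell>0$. Hence $\mu$ has a zero in the open orbit. Pulling back the metric by an element of $G$, we may assume that $\mu(p_1)=0$.

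By Theorem \ref{GluingThm}, $Y_3=\Bl_{p_1}Y_2$ has an extremal metric in the class $L_2-\delta_3E_{11}$. The stabiliser of $p_1$ in $G$ is finite, so $Y_3$ has no nonzero holomorphic vector fields, and the metric is cscK.

The surface $X$ is obtained from $Y_3$ by two more blowups, which create no vector fields. Applying Theorem \ref{GluingThm} twice more, we find a cscK metric on $X$ in the rational class
\begin{equation*}
\Omega=L_2-\delta_3E_{11}-\delta_4E_{12}-\delta_5E_{13}.
\end{equation*}
By \eqref{AnticanonicalS} the intersection numbers of $-K_S$ with $\alpha_1,\alpha_2,\alpha_3$ are $4,1,1$. So $\Phi(\Omega)$ is close to $(\frac23,\frac16,\frac16)$, and we have proved

\begin{prop}\label{ExistenceProp}
Let $X$ be an unnodal surface of type $\widetilde{E}_6$. Then $H^0(X,T_X)=0$ and, for any plane model, there is a rational class $\Omega\in\cC(X)$ such that $\Phi(\Omega)$ lies in the open hexagon centred at $e_1$.
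\end{prop}

\subsection{Proof of Theorem \ref{HoneycombThm}}\label{ProofSec}
The vanishing of $H^0(X,T_X)$ and part $(ii)$ follow from Proposition \ref{ExistenceProp} and Lemma \ref{ModelsLemma}. The first claim in $(i)$ follows from Proposition \ref{InstabilityProp} and the same Lemma.

Since $h^{2,0}(X)=0$, the K\"ahler cone is open in $H^2(X,\R)$. The set $\Phi^{-1}(\cH)$ is its intersection with a union of rational polyhedral cones, so rational classes are dense in $\Phi^{-1}(\cH)$. If this set contained a cscK class, then by Theorem \ref{ClassicalThm} it would contain a $K$-stable polarisation. This is impossible, which proves $(i)$.

Finally, $\Phi$ maps each connected component of $\cC(X)$ into a single open hexagon, by $(i)$, and all hexagons occur, by $(ii)$. So there are infinitely many components. \qed

\section{Unnodal surfaces}\label{ExamplesSec}
\subsection{Rational elliptic surfaces}
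Let $C$ be a smooth cubic meeting $\ell$ in distinct points $p_1,p_2,p_3$, none of which is a flex, and let $C_i$ be the germs of $C$. Then $X$ resolves the base locus of the pencil $|C,3\ell|$, and $D$ is a fibre of type $IV^*$.

Each member of the pencil other than $3\ell$ meets $\ell$ only at the $p_i$, where it is smooth and has contact of order at least $3$ with $C$. A line contained in such a member would pass through some $p_i$ and make it a flex of $C$. So all fibres other than $D$ are irreducible. Since $(-2)$-curves are orthogonal to $K_X$, they lie in reducible fibres. Thus $X$ is unnodal.

\subsection{Surfaces without automorphisms}
Let $f_1,f_2$ be affine coordinates on $\PP^2\setminus\ell$, and set $f_3=1-f_1-f_2$. Let $p_i$ be the point at infinity of the line $\{f_i=0\}$. Fix $a_1,a_2,a_3\in\C$, \emph{algebraically independent over $\Q$}, and let $C_i$ be the germ at $p_i$ of the conic
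\begin{equation*}
f_if_{i+1}=a_i\qquad\text{(indices modulo }3).
\end{equation*}
Its tangent line is $\{f_i=0\}$, which has contact of order exactly $2$ with it. So \eqref{TangentClass} holds on the corresponding surface $X$ of type $\widetilde{E}_6$.

We use the period map of \cite{Loo,Sak}. The form $\eta=df_1\wedge df_2=df_i\wedge df_{i+1}$ has divisor $-D$ on $X$. As the support of $D$ is simply connected, the exact sequence of the pair $(X,X\setminus D)$ identifies $H_2(X\setminus D,\Z)$ with $Q$. So there is a homomorphism
\begin{equation*}
\chi\!:Q\to\C,\qquad\chi(\alpha)=\frac1{2\pi\sqrt{-1}}\int_\alpha\eta.
\end{equation*}
In the coordinates $\xi=f_if_{i+1}$, $z=1/f_{i+1}$ at a general point of $\Theta_{i2}=\{z=0\}$ we have $\eta=-d\xi\wedge dz/z$. The curves $T_i$ and $P_i$ meet $\Theta_{i2}$ at $\xi=0$ and $\xi=a_i$. We represent $\alpha_i=T_i-P_i$ in $X\setminus D$ by removing small discs around these points from $T_i$ and $P_i$, and joining the boundary circles by a tube over a path in $\Theta_{i2}\setminus\Theta_{i1}$. Since $\eta$ restricts to zero on complex curves, the residue theorem gives
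\begin{equation*}
\chi(\alpha_i)=\pm a_i.
\end{equation*}

\begin{prop}\label{TrivialAutProp}
The surface $X$ is unnodal and $\Aut(X)$ is trivial.
\end{prop}
\begin{proof}
A smooth rational $(-2)$-curve not contained in $D$ has $D$-degree zero, so it is disjoint from $D$. Its class is then a nonzero element of $\ker\chi$. But $\chi$ is injective, so $X$ is unnodal.

An automorphism $\psi$ therefore permutes the curves \eqref{Thetas} and preserves $D$. Hence $\psi^*\eta=\zeta\eta$ for a constant $\zeta$, and $\chi\circ\psi_*=\zeta\chi$ on $Q$. So $\zeta$ is an eigenvalue of an integral matrix, and is algebraic. As the $a_i$ are linearly independent over $\overline{\Q}$, the map $\psi_*$ is multiplication by $\zeta$ on $Q$. It fixes $K_X\in Q$, so it is the identity on $Q$.

Suppose $\psi(\Theta_{i2})=\Theta_{j2}$. Then $\psi(P_i)-P_j$ is orthogonal to the curves \eqref{Thetas}, so it lies in $Q$, and its intersection numbers with $\alpha_1,\alpha_2,\alpha_3$ form the vector $e_i-e_j$. For any element of $Q$ these three numbers are congruent modulo $3$, since $\alpha_k^2=-2$ and $\alpha_k\cdot\alpha_l=1$ for $k\neq l$. So $i=j$, and $\psi(P_i)-P_i$ lies in the radical $\Z K_X$ of $Q$. As $(P_i+nK_X)^2=-1-2n$, we get $\psi(P_i)=P_i$.

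Thus $\psi$ preserves all the curves contracted by $\pi$, and descends to $\PP^2$. It preserves $\ell$ and, by \eqref{TangentClass}, each line $\{f_i=0\}$. These four lines are in general position, so $\psi$ is the identity.
\end{proof}

Theorem \ref{MainThm} follows from Proposition \ref{TrivialAutProp} and Theorem \ref{HoneycombThm}.

\section{Tensor products and higher dimensions}\label{ConsequencesSec}
This Section contains the proofs of Corollaries \ref{TensorCor} and \ref{HigherCor}. Let $X$ be the surface of Proposition \ref{TrivialAutProp}.

Choose rational cscK classes $\Omega$, $\Omega'$ lying over different hexagons. The segment joining them meets one of the rational polyhedral cones lying over $\cH$. It does so in a closed interval (possibly a point) with rational endpoints, which contains neither $\Omega$ nor $\Omega'$. So $(1-r)\Omega+r\Omega'$ is $K$-unstable for some rational $r\in(0,1)$. Clearing denominators gives Corollary \ref{TensorCor}.

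For $n>2$, let $Z$ be an $(n-2)$-dimensional product of del Pezzo surfaces of degree $5$ and at most one curve of genus $2$. It is cscK by \cite{TY} and uniformisation. The manifold $M=X\times Z$ has no nonzero holomorphic vector fields, and satisfies
\begin{equation*}
h^{2,0}(M)=0,\qquad H^2(M,\Q)=H^2(X,\Q)\oplus H^2(Z,\Q).
\end{equation*}
Let $\Psi\!:\Ka(M)\to\cA$ be restriction to $X$ followed by $\Phi$. Product metrics show that $\Psi(\cC(M))$ meets each open hexagon.

On the other hand, the product with $Z$ of a destabilising test configuration for $X$ destabilises $M$, since it has the same average weights. So all polarisations in $\Psi^{-1}(\cH)$ are $K$-unstable. As in Section \ref{ProofSec}, it follows that $\Psi(\cC(M))$ is disjoint from $\cH$, and so that $\cC(M)$ has infinitely many components. This proves Corollary \ref{HigherCor}.

\end{document}
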